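\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\dd}{\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Co}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\title[Corotational blowup in every supercritical dimension]{Finite-time blowup for corotational wave maps into negatively curved targets in every supercritical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For every $d\geq3$ we find a complete rotationally symmetric metric of pinched negative curvature on $\R^d$ and a corotational wave map from $\R^{1+d}$ into it that has smooth compactly supported data and becomes singular in finite time. The range of dimensions is optimal. Self-similar profiles do not exist for $d\leq5$, and our solutions are discretely self-similar. For $d\geq4$ blowup persists under small corotational perturbations of the data. For $d\geq7$ the curvature can in addition be taken arbitrarily close to $-1$. The proof is a fixed point argument for a wave that grazes a thin shell in the target and thereby emits a smaller copy of itself. It uses no computer assistance.
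\end{abstract}
\maketitle

\section{Introduction and main result}

A smooth map $U$ from Minkowski space $\R^{1+d}$ to a Riemannian manifold $(\mathcal N,h)$ is a wave map if
\[
 D_t\partial_tU=\sum_{j=1}^dD_j\partial_jU,
\]
with $D$ the induced connection on $U^*T\mathcal N$. Dilation by $\ell$ preserves solutions and multiplies the conserved energy by $\ell^{d-2}$, so the supercritical dimensions are $d\geq3$. We study corotational maps. The target is then $\R^d$ with a rotationally symmetric metric, and $U(t,x)=\psi(t,|x|)x/|x|$ in normal coordinates at the pole. The system reduces to one real equation for $\psi$, which is defocusing when the curvature is negative.

For $d=2$ such maps into negatively curved targets are globally regular, by Shatah and Tahvildar-Zadeh \cite{STZ}. Negatively curved targets with corotational blowup were found by Cazenave, Shatah and Tahvildar-Zadeh \cite{CST} for $d=7$, and by Donninger and Glogi\'c \cite{DG} for $d\geq8$, with a proof of stability for $d=9$. The case $3\leq d\leq6$ was recorded as open in \cite{Glogic}. Wei \cite{Wei} recently settled $d=6$, leaving the dimensions three, four and five. All these examples are self-similar. For defocusing semilinear wave equations, discretely self-similar blowup was constructed by Tao \cite{Tao} for systems with a designed potential, and by Cadiot, Ionescu and Palasek \cite{CIP}, with computer assistance, for certain scalar power nonlinearities in dimensions $6$, $7$ and $9$.

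Here we settle the corotational problem in all dimensions. No choice of self-similar profile can do this, since none exists for $3\leq d\leq5$ (Proposition~\ref{prop:noss}). As in \cite{Tao,Wei}, the nonlinearity is chosen together with the solution, but the mechanism is different.

\begin{theorem}\label{thm:main}
Let $d\geq3$. There are a complete smooth rotationally symmetric metric $h$ on $\R^d$, constants $0<c\leq C<\infty$ and $0<\lambda<1$, and smooth compactly supported corotational data with the following properties. All sectional curvatures satisfy $-C\leq K_h\leq-c$. The wave map $U$ is smooth on $[0,1)\times\R^d$, and
\begin{gather}
 U(1-\lambda\tau,\lambda x)=-U(1-\tau,x)\qquad(0<\tau\leq1,\ |x|\leq\tau),\label{eq:dss}\\
 \frac c{1-t}\leq\max_{|x|\leq1-t}\bigl(|\partial_tU|_h+|d_xU|_h\bigr)\leq\frac C{1-t}.\label{eq:rate}
\end{gather}
In particular the forward lifespan is exactly one. Given $\eta>0$, the following can be arranged at the same time.
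\begin{enumerate}
\item[(i)] If $d\geq4$, all sufficiently close smooth compactly supported corotational data have finite forward lifespan. Distance is measured by the norm of $(\psi/r,\psi_t/r)$, $r=|x|$, as radial functions in $H^s\times H^{s-1}(\R^{d+2})$, where $s=2d+6$.
\item[(ii)] If $d\geq5$, then $h_{\mathrm{hyp}}\leq h\leq(1+\eta)h_{\mathrm{hyp}}$, where $h_{\mathrm{hyp}}$ is the hyperbolic metric. If $d\geq7$, then also $|K_h+1|\leq\eta$.
\end{enumerate}
\end{theorem}

The target is obtained from an almost flat hyperbolic space by increasing the slope of the warping function across a thin spherical shell, which we call a wall. An almost free wave touches the wall tangentially to an incoming characteristic and emits an incoming pulse of width $\lambda\ll1$. The pulse focuses and becomes a copy of the original wave, at scale $\lambda$ and with the opposite sign. Section~\ref{sec:graze} analyzes this step. Focusing amplifies the pulse by $\lambda^{-(d-1)/2}$, so for $d\geq4$ a weak emission suffices. For $d=3$ the pulse must be as steep as the wave that emits it. The emission is then a nonlinear problem, which we solve in Section~\ref{sec:walls} with a wall that has a smoothed cusp. Section~\ref{sec:completion} closes the cycle.

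\section{Corotational reduction and free waves}

Throughout, $a=(d-1)/2\geq1$ and $s=2d+6$.

\subsection{Rotationally symmetric metrics with a wall}

If $g$ is smooth and odd, $g'(0)=1$, and $g>0$ on $(0,\infty)$, then $h=\dd\rho^2+g(\rho)^2h_{\Sph^{d-1}}$ is a smooth complete metric on $\R^d$. Its sectional curvatures lie between $-g''/g$ and $(1-g'^2)/g^2$; see \cite[Ch.~7]{ONeill}. Suppose $0<k_-\leq g''/g\leq k_+$. As in \cite{Wei}, the identity $g'^2-1=2\int_0^\rho g'g''$ then gives $-k_+\leq K_h\leq-k_-$.

A \emph{wall} is a smooth nondecreasing function $H$ on $\R$ that vanishes on $(-\infty,-2]$ and is constant near $+\infty$. For a wall $H$ and positive numbers $\mu,A,m,\delta$ with $m\geq4\delta$, put
\begin{equation}\label{eq:g}
 g=g_\mu+\gamma,\qquad g_\mu(\rho)=\frac{\sinh(\sqrt\mu\rho)}{\sqrt\mu},\qquad
 \gamma(\rho)=A\int_0^\rho H\Bigl(\frac{|\sigma|-m}\delta\Bigr)\dd\sigma.
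\end{equation}
The function $\gamma$ vanishes on $[0,m/2]$ and is convex on $[0,\infty)$, and $g_\mu(\rho)\geq\rho$ there. Hence, for $\rho>0$,
\begin{equation}\label{eq:curv}
 1\leq\frac g{g_\mu}\leq1+A\|H\|_\infty,\qquad
 \frac\mu{1+A\|H\|_\infty}\leq\frac{g''}g\leq\mu+\frac{2A\|H'\|_\infty}{m\delta}.
\end{equation}
So every metric of the form \eqref{eq:g} has pinched negative curvature.

\subsection{The scalar wave equation}

With $F=gg'$, a corotational map is a wave map exactly when
\begin{equation}\label{eq:radial}
 \psi_{tt}-\psi_{rr}-\frac{2a}r\psi_r+\frac{2a}{r^2}F(\psi)=0.
\end{equation}
This equation is invariant under
\[
 \psi^\tau(t,r)=\psi(t+\tau,r),\qquad(\Lambda_\lambda\psi)(t,r)=-\psi(\lambda t,\lambda r).
\]
The standard substitution $\psi=rw$ turns it into an equation for a radial function on $\R^{d+2}$,
\begin{equation}\label{eq:lift}
 w_{tt}-\Delta w+2a\,w^3J(rw)=0,\qquad J(\rho)=\frac{F(\rho)-\rho}{\rho^3}.
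\end{equation}
Since $J$ is smooth and even, the nonlinearity is smooth. A smooth $w$ gives a smooth map $U=w(t,|x|)x$. Solutions with $F(\rho)=\rho$ will be called \emph{free waves}.

We use the null coordinates $u=t-r$, $v=t+r$ and the cones $\Co_T=\{t\geq-T,\ r\geq0,\ v\leq0\}$. Write $\psi[t]=(\psi,\psi_t)(t,\cdot)$. Let $X^k_T$ be the space of pairs $(rw_0,rw_1)$, normed by the norm of the radial pair $(w_0,w_1)$ in $H^k\times H^{k-1}$ of the ball of radius $T$ in $\R^{d+2}$.

We use the usual local theory for \eqref{eq:lift}, which follows from energy and Moser estimates on cones \cite[Chs.~13 and 16]{Taylor}. For $k\geq s-1$, data $\psi[-T]\in X^k_T$ determine a unique local solution in $\Co_T$, with finite speed of propagation. It continues, and keeps its regularity, for as long as $w$ is bounded. It depends continuously on the data and on $J\in C^\infty_\loc$. The same holds on the whole space for compactly supported data.

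For $g=g_\mu$ we have $J=O(\mu)$ in $C^\infty_\loc$. Take data in a bounded subset of $X^s_T$ and extend them with compact support. For small $\mu$ the solution for $g_\mu$ then exists up to $t=0$. The pair $(w,w_t)$ is bounded in $H^s\times H^{s-1}$ and differs there by $O(\mu)$ from the free evolution. In particular this solution is $O(\mu)$-close to the free wave in $C^2(\Co_T)$. We call it the \emph{background wave} of the data.

Finally, for $k\geq s$ and $0<\ell\leq1$,
\begin{equation}\label{eq:shrink}
 \bigl\|\bigl(r\ell w_0(\ell r),r\ell^2w_1(\ell r)\bigr)\bigr\|_{X^k_T}
 \leq C_{k,T}\,\ell\,\|(w_0,w_1)\|_{H^k\times H^{k-1}(\R^{d+2})}.
\end{equation}
Indeed, derivatives of order $j\leq d+2$ are bounded by Sobolev embedding, and those of higher order gain a factor $\ell^{j-(d+2)/2}\leq1$ in $L^2$.

\subsection{Absence of self-similar profiles below dimension six}

The following observation explains the form of Theorem~\ref{thm:main} and is not used in its proof. The restrictions that smoothness at the light cone imposes on a profile were already studied in \cite{CST}.

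\begin{proposition}\label{prop:noss}
Let $3\leq d\leq5$ and $g''\geq0$ on $[0,\infty)$. If $Q\in C^\infty[0,1]$, $Q(0)=0$, and $Q(r/|t|)$ solves \eqref{eq:radial} for $r<-t$, then $Q=0$.
\end{proposition}
\begin{proof}
Put $y=r/|t|$ and $W=yQ'$, so that $\psi_t=W/|t|$. Differentiating \eqref{eq:radial} in $t$ gives
\[
 (1-y^2)W''+\Bigl(\frac{2a}y-4y\Bigr)W'=VW,\qquad V=2+\frac{2aF'(Q)}{y^2}>0.
\]
With $p=y^{2a}(1-y^2)^{2-a}$ we get $(pWW')'=pW'^2+pVW^2/(1-y^2)$. The function $pWW'$ vanishes at $0$. It also vanishes at $1$: if $a<2$ then $p(1)=0$, and if $a=2$ the equation forces $W(1)=0$. Therefore $W=0$.
\end{proof}

\subsection{Free waves with prescribed incoming radiation}

Let $I^\theta f(y)=\Gamma(\theta)^{-1}\int_{-\infty}^y(y-\sigma)^{\theta-1}f(\sigma)\,\dd\sigma$. These operators satisfy $I^\theta I^{\theta'}=I^{\theta+\theta'}$. They are isomorphisms of the space of smooth functions on $(-\infty,0]$ that vanish on $(-\infty,-2]$. For $N$ in this space define $\omega$ by $N=2^a\Gamma(a+1)I^a\omega$, and set
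\begin{equation}\label{eq:poisson}
 \Psi_N(t,r)=\int_u^v\omega(\sigma)\Bigl(1-\frac{(\sigma-t)^2}{r^2}\Bigr)^a\dd\sigma
 =\int\omega(\sigma)\,k\Bigl(\frac{v-\sigma}r\Bigr)\dd\sigma,
\end{equation}
where $k(\xi)=(\xi(2-\xi))_+^a$. This is Poisson's classical formula: up to a constant, $\Psi_N/r$ is the average over all directions in $\R^{d+2}$ of the plane waves with profile $\omega$. Thus $\Psi_N$ is a smooth free wave on $\{v\leq0\}$. It vanishes for $v\leq-2$, and for $t\leq-4$
\begin{equation}\label{eq:rad}
 r^a\Psi_N=\int_{-\infty}^v\omega(\sigma)(v-\sigma)^a\Bigl(2-\frac{v-\sigma}r\Bigr)^a\dd\sigma
 =\int_{-\infty}^vN+O(r^{-1}).
\end{equation}
In particular $\Psi_N\to0$ uniformly as $t\to-\infty$.

\section{The wave emitted by a wall}\label{sec:graze}

\subsection{Peaks and the layer problem}

We call $b\in C^2(\Co_T)$ \emph{peaked} if $|b|$ attains its maximum $M$ at a single point, this point is $(u,v)=(-2r_0,0)$ with $0<r_0<T$, and at this point
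\[
 b=M,\qquad\alpha:=b_v>0,\qquad\beta:=-\tfrac12b_{uu}>0.
\]
The property survives perturbations that are uniformly small on $\Co_T$ and $C^2$-small near the peak. Indeed, any new maximum point is close to the old one. It lies on $v=0$ because $b_v>0$, and it is unique by concavity in $u$. The numbers $M,r_0,\alpha,\beta$ vary continuously. Define
\begin{equation}\label{eq:A}
 q(b)=\Bigl(\frac{r_0\alpha}M\Bigr)^{a-1}\Bigl(\frac M{r_0^2\beta}\Bigr)^{1/2},\qquad
 A(b,\delta)=\frac{2\,\delta^{a-3/2}M^{1/2-a}}{a\,q(b)}.
\end{equation}
Note that $q(Bb)=q(b)$ for constants $B>0$.

From now on $x$ and $y$ are real variables, which will be rescalings of $u$ and $v$. For a wall $H$ and $\varepsilon\geq0$, the \emph{layer problem} is
\begin{equation}\label{eq:layer}
 z=y-x^2-\varepsilon Z,\qquad Z(x,y)=\int_{-\infty}^y\int_{-\infty}^xH(z)\,\dd x'\,\dd y'.
\end{equation}
Since $Z\geq0$, the integrand is supported in $y-x^2\geq-2$. So \eqref{eq:layer} is a Volterra equation with a smooth, globally Lipschitz nonlinearity. It has a unique solution on $\R^2$, smooth in $(x,y,\varepsilon)$. We put
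\[
 N(y)=\int_\R H(z(x,y))\,\dd x\geq0,\qquad\Psi_{H,\varepsilon}=\Psi_N.
\]

\subsection{Passage to the next scale}

\begin{proposition}\label{prop:step}
Let $\lambda_n,\mu_n\to0$ be positive. Let $f_n$ be bounded in $X^s_{T'}$ and converge in $X^{s-1}_{T'}$ to data whose free wave $b_\infty$ is peaked. Let $b_n$ be the background wave of $f_n$ for $\mu_n$, and let $H_n\to H$ in $C^\infty_\loc$, all these functions being walls. Define $g_n$ by \eqref{eq:g} with
\[
 H_n,\qquad\mu_n,\qquad m=M(b_n),\qquad\delta=\alpha(b_n)\lambda_n,\qquad A=A(b_n,\delta).
\]
Put $\varepsilon=1/(r_0\alpha)(b_\infty)$ if $d=3$ and $\varepsilon=0$ if $d\geq4$, and let $\Psi=\Psi_{H,\varepsilon}$. Let $T\geq4$ be such that $|\Psi|\leq M(b_\infty)/3$ for $t\leq-T$.

Then for large $n$ the solution $\psi_n$ for $g_n$ with data $f_n$ exists in $\Co_{T'}\cap\{t\leq-\lambda_nT\}$, and
\[
 (\Lambda_{\lambda_n}\psi_n)[-T]\longrightarrow\Psi[-T]\qquad\text{in }X^s_T.
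\]
\end{proposition}
\begin{proof}
We have $b_n\to b_\infty$ in $C^2$, so $b_n$ is peaked for large $n$ and its parameters converge. We drop the index $n$ except on $H_n$. Constants do not depend on $n$.

\emph{Step 1: reduction to a strip.} Set
\[
 x=(u+2r_0)\sqrt{\beta/\delta},\qquad y=v/\lambda,\qquad z_0=(b-M)/\delta.
\]
By Taylor's formula $z_0\to y-x^2$ locally uniformly. Let $\mathcal B=\{|x|\leq3,\ -3\leq y\leq0\}$. In a fixed neighborhood of the peak, $b$ is increasing in $v$ and concave in $u$. Outside that neighborhood, $|b|$ is bounded away from $M$. Consequently
\begin{equation}\label{eq:outside}
 |b|\leq M-\tfrac52\delta\qquad\text{outside }\mathcal B.
\end{equation}
Write $F=F_\mu+G$ with $F_\mu=g_\mu g_\mu'$. Then $G(\rho)=0$ for $|\rho|\leq M-2\delta$. The set $\{x\leq-3\}\cup\{y\leq-3\}$ contains the causal past of each of its points, so $\psi=b$ there. It remains to study the strip
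\[
 \mathcal S=\{x\geq-3,\ -3\leq y\leq0,\ t\leq-\lambda T\},
\]
on which $r\geq|t|/4\geq\lambda$. Define $\zeta$ and $P$ by
\[
 \psi=b-(\lambda/r)^a\zeta,\qquad P(b,\psi)=\int_0^1F_\mu'\bigl(b+\theta(\psi-b)\bigr)\dd\theta-1.
\]
Then $P\to0$ in $C^\infty_\loc(\R^2)$. Subtracting the equations for $\psi$ and $b$ gives
\begin{equation}\label{eq:zeta}
 \zeta_{tt}-\zeta_{rr}=4\zeta_{uv}
 =-\frac{a(a+1)+2aP(b,\psi)}{r^2}\,\zeta+2a\lambda^{-a}r^{a-2}G(\psi),
\end{equation}
with $\zeta=0$ on $x=-3$ and on $y=-3$.

\emph{Step 2: uniform convergence.} We solve this characteristic problem in its integral form. Since $G=g\gamma'+\gamma g_\mu'$ and $A\delta\to0$,
\[
 G(M+\delta z)=AM\widehat H_n(z),\qquad\widehat H_n\to H\quad\text{in }C^\infty_\loc.
\]
Definition \eqref{eq:A} says that $\frac a2\lambda^{1-a}\sqrt{\delta/\beta}\,r_0^{a-2}AM=1$. Hence on $\mathcal B$, for bounded $\zeta$, equation \eqref{eq:zeta} reads
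\[
 \zeta_{xy}=(r/r_0)^{a-2}\widehat H_n(z)+O(\lambda^{3/2}),\qquad
 z=z_0-\frac{\lambda^{a-1}}{\alpha r^a}\,\zeta.
\]
The coefficient of $\zeta$ in the second formula tends to $\varepsilon$. By Gronwall's inequality the solution exists on $\mathcal B$ and converges uniformly to the function $Z$ of \eqref{eq:layer}.

On $\mathcal S\cap\{x\geq3\}$ we first continue $\zeta$ with the $G$ term omitted, and compare it with
\[
 \zeta_*=(r/\lambda)^a\Psi(t/\lambda,r/\lambda).
\]
This function solves \eqref{eq:zeta} with $P=G=0$ and vanishes on $y=-3$. By \eqref{eq:rad} it is bounded, and on $x=3$ it equals $\int_{-\infty}^yN+O(\lambda)=Z(3,y)+O(\lambda)$. Along each line $v=\mathrm{const}$ in $\mathcal S$ we have $\int r^{-2}\dd u\leq2/\lambda$, and $v$ ranges over an interval of length $3\lambda$. Moreover $P=o(1)$ as long as $|\zeta-\zeta_*|\leq1$. Gronwall's inequality in $v$ therefore gives existence and
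\begin{equation}\label{eq:unif}
 \sup_{\mathcal S\cap\{x\geq3\}}|\zeta-\zeta_*|\to0.
\end{equation}

We check that the omitted term vanishes. Fix $r_1>0$ such that $|b|\leq M/3$ for $r\leq r_1$. For these $r$, \eqref{eq:unif} and the choice of $T$ give $|\psi|\leq2M/3+o(1)$. For $r\geq r_1$, \eqref{eq:rad} and $N\geq0$ give $-o(1)\leq\zeta\leq C$, and so
\[
 b-C\delta\leq\psi\leq b+o(\delta).
\]
By \eqref{eq:outside}, and because $\min b$ is bounded away from $-M$, this gives $|\psi|\leq M-2\delta$. Thus $\zeta$ solves the full problem on $\mathcal S$. By uniqueness it represents the actual solution, for which $w$ is therefore bounded. Hence $\psi$ exists up to $t=-\lambda T$.

\emph{Step 3: derivatives.} For $-T'\leq t\leq-\lambda T$, let $\|f\|_j$ be the $H^j([-3,0])$ norm of $y\mapsto f(t,|t|+\lambda y)$. We have $\|b\|_s\leq C$. To see this write $b=rw$. Derivatives of $w$ of order at most $d+2$ are bounded, and for $d+2<j\leq s$ the inequality $r\geq\lambda$ gives
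\[
 \|(\lambda\partial_r)^jw\|_0\leq C\lambda^{j-(d+2)/2}\|w\|_{H^s(\R^{d+2})}\leq C.
\]
The $G$ term is present only for $t$ in an interval $\mathcal T$ of length $O(\sqrt\lambda)$ around $-r_0$. For those times $z_0$ and $z$ are bounded on $-3\leq y\leq0$, and $\|z_0\|_s\leq C$. Indeed, $\lambda\partial_rz_0$ is bounded and $\|(\lambda\partial_r)^jz_0\|_0\leq C\lambda^{j-3/2}$ for $2\leq j\leq s$.

Let $e(t)=\|\lambda\zeta_t\|_s+\|\lambda\zeta_r\|_s$. It is finite, since $\zeta$ has zero data and the right side of \eqref{eq:zeta} lies in $H^s$. Also $\|\zeta\|_{s+1}\leq Ce$, since $\zeta=0$ for $y\leq-3$. Apply the one-dimensional energy inequality on $r\leq|t|$ to \eqref{eq:zeta}. Estimate the compositions by Moser's inequality, using the uniform bounds of Step 2 and $\lambda^{1-a}A=O(\lambda^{-1/2})$. The result is
\[
 e(t)\leq C\int_{-T'}^t\Bigl(\frac\lambda{t'^2}+\lambda^{-1/2}\mathbf 1_{\mathcal T}(t')\Bigr)\bigl(1+e(t')\bigr)\dd t'.
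\]
The weight has bounded integral, so $e\leq C$.

Consider $\zeta(\lambda t,\lambda r)$ for $-T-1\leq t\leq-T$. Its Cauchy data are bounded in $H^{s+1}\times H^s$, and by \eqref{eq:zeta} it is bounded in $C^2$. It vanishes for $r\leq1$. By \eqref{eq:unif} it tends to $r^a\Psi$ uniformly, hence in $C^1$. By interpolation its data at $t=-T$ converge in $H^s\times H^{s-1}$. Finally,
\[
 \Lambda_\lambda\psi=\Lambda_\lambda b+r^{-a}\zeta(\lambda t,\lambda r),
\]
and $(\Lambda_\lambda b)[-T]=O(\lambda)$ in $X^s_T$ by \eqref{eq:shrink}.
\end{proof}

\section{The choice of wall}\label{sec:walls}

To repeat the step, we need the emitted wave to be peaked. In dimension three it must also reproduce the value of $\varepsilon$.

\subsection{A model wave}

\begin{lemma}\label{lem:model}
Let $d\geq3$. There are a wall $H_*$, vanishing on $(-\infty,-1]$, and a smooth free wave $\Phi$ on $\{v\leq1\}$, positive for $v>-1$, $r>0$, with the following properties.
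\begin{enumerate}
\item[(a)] $\Psi_{H_*,0}=\Phi$ and $\Psi_{BH_*(\cdot+1),0}=B\Phi^1$ on $\{v\leq0\}$, for all $B>0$.
\item[(b)] For $|\tau|\leq1/2$ the translate $\Phi^\tau$ is peaked on every $\Co_T$ with $T\geq2$, and
\[
 \Bigl|\frac{M(\Phi^\tau)}{M(\Phi)}-(1+\tau)\Bigr|<\frac1{20},\qquad
 \Bigl|\frac{q(\Phi^\tau)}{q(\Phi)}-1\Bigr|<\frac1{20},\qquad r_0(\Phi)>\frac12.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
First insert $\omega=\mathbf 1_{[-1,\infty)}$ in \eqref{eq:poisson}. The result vanishes for $v\leq-1$, and for $v>-1$ it equals
\[
 (v+1)\,\varphi\Bigl(\frac{v+1}r\Bigr),\qquad\varphi(\xi)=\frac1\xi\int_0^\xi k.
\]
The function $\xi^2\varphi'=\xi k-\int_0^\xi k$ has derivative $\xi k'$. So it increases from zero on $(0,1)$, has negative derivative on $(1,2)$, and is a negative constant for $\xi\geq2$. Hence $\varphi$ has a unique maximum point $\xi_0$, which lies in $(1,2)$ and is nondegenerate. The translate by $\tau$ therefore has a unique peak, near which it is smooth, with
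\[
 r_0=\frac{1+\tau}{\xi_0},\qquad M=(1+\tau)\varphi(\xi_0),\qquad\alpha=\varphi(\xi_0),\qquad\beta=\frac{\beta_0}{1+\tau}
\]
for some $\beta_0>0$. In particular $q$ does not depend on $\tau$.

Now take $\omega$ smooth and nondecreasing, vanishing exactly on $(-\infty,-1]$ and equal to $1$ on $[-1+\iota,\infty)$, and define $\Phi$ by \eqref{eq:poisson}. This changes the wave by $O(\iota)$ uniformly, since $0\leq k\leq1$. The change is $O(\iota)$ in $C^2$ near the peaks, since $k$ is smooth near $\xi_0$. So (b) holds for small $\iota$.

The function $\pi^{-1/2}2^a\Gamma(a+1)I^{a-1/2}\omega$ is smooth and nondecreasing. Let $H_*$ be a wall that agrees with it on $(-\infty,1]$. For $\varepsilon=0$ the layer problem gives $N(y)=\int H(y-x^2)\,\dd x=\sqrt\pi I^{1/2}H(y)$, and (a) follows.
\end{proof}

\subsection{A wall with a cusp in dimension three}

For $d=3$ we have $\omega=N'/2$. Integration by parts in \eqref{eq:poisson} gives
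\begin{equation}\label{eq:three}
 \Psi_N=\int_{-1}^1N(t+r\theta)\,\theta\,\dd\theta,\qquad
 r\partial_v\Psi_N=N(v)-\int_{-1}^1N(t+r\theta)\bigl(\tfrac12+\theta\bigr)\dd\theta.
\end{equation}
A weak logarithmic spike of $N$ at $v=0$ thus makes $r_0\alpha$ large and hardly changes $\Psi_N$. Such a spike is emitted by a wall that grows like an inverse square root.

\begin{lemma}\label{lem:cusp}
Let $d=3$. There are a compact interval $\I\subset(0,\infty)$ and walls $H_\varepsilon$, depending continuously on $\varepsilon\in\I$ in $C^\infty_\loc$, such that $\Phi_\varepsilon:=\Psi_{H_\varepsilon,\varepsilon}$ is peaked on every $\Co_T$ with $T\geq2$, and $1/(r_0\alpha)(\Phi_\varepsilon)$ lies in the interior of $\I$.
\end{lemma}
\begin{proof}
Let $\kappa>0$ be small, and put
\[
 \nu=\exp(-\kappa^{-2}),\qquad\I=\bigl[\tfrac9{10}\kappa,\tfrac{11}{10}\kappa\bigr].
\]
Constants below do not depend on $\kappa$ or on $\varepsilon\in\I$. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[-1/2,\infty)$. Choose a wall $H_c$ with
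\[
 H_c(z)=\kappa\,\chi(z)(\nu-z)^{-1/2}\qquad(z\leq0).
\]
For $z\leq0$ it satisfies $0\leq H_c'\leq C\kappa(\nu-z)^{-3/2}$. Let $z$ solve \eqref{eq:layer} with $H=H_*+H_c$. Then $z=y-x^2$ for $y\leq-1$.

\emph{Step 1: the solution reaches the cusp.} Put $\bar z(y)=\max_xz(x,y)$ and $p=\nu-\bar z$. Let $Y>-1$ be maximal such that
\begin{equation}\label{eq:boot}
 \bar z\leq0,\qquad|z_{xx}+2|\leq\tfrac1{10}\qquad(y\leq Y).
\end{equation}
In this range $p\geq\nu$, the maximum is attained at a single point $\xi(y)$ depending smoothly on $y$, and
\begin{equation}\label{eq:parab}
 \nu-z\geq p+\tfrac{19}{20}(x-\xi)^2,\qquad|z_x|\leq3|x-\xi|.
\end{equation}
In particular $H(z)=0$ for $|x-\xi|\geq2$, and
\[
 \int_{-\infty}^\xi H(z)\,\dd x\leq C+\kappa\int_0^2\bigl(\nu+\tfrac{19}{20}x^2\bigr)^{-1/2}\dd x\leq C+\frac{0.52}\kappa.
\]
Since $\bar z'=z_y(\xi,y)=1-\varepsilon\int_{-\infty}^\xi H(z)\,\dd x$, we obtain for small $\kappa$
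\begin{equation}\label{eq:speed}
 \tfrac13\leq\bar z'\leq1.
\end{equation}
Thus $Y\leq2$, and $p\leq2$ on $[-1,Y]$. Differentiating $z_x(\xi,y)=0$ gives $\xi'=\varepsilon H(\bar z)/z_{xx}$, so $|\xi'|\leq C\kappa p^{-1/2}$. By \eqref{eq:speed},
\[
 |\xi(y)-\xi(y_1)|\leq C\kappa\sqrt{p(y)}\qquad(-1\leq y\leq y_1\leq Y).
\]
Fix $x$ and $y_1$, and let $\ell=|x-\xi(y_1)|$. For $-1\leq y\leq y_1$, the last inequality and \eqref{eq:parab} give
\[
 |z_x|\leq C(\ell+\kappa\sqrt p),\qquad\nu-z\geq(p+\ell^2)/C.
\]
Now $z_{xx}(x,y_1)+2=-\varepsilon\int_{-1}^{y_1}H'(z)z_x\,\dd y$. The term $H_*'$ contributes $O(\kappa)$. In the other term we use $p$ as the variable of integration, and find
\begin{equation}\label{eq:zxx}
 |z_{xx}+2|\leq C\kappa+C\kappa^2\int_\nu^2\frac{\ell+\kappa\sqrt p}{(p+\ell^2)^{3/2}}\,\dd p
 \leq C\kappa+C\kappa^2\Bigl(2+\kappa\log\frac2\nu\Bigr)\leq C\kappa.
\end{equation}
This improves the second condition in \eqref{eq:boot}. Therefore $\bar z(Y)=0$. By \eqref{eq:speed}, $Y$ depends continuously on $\varepsilon$.

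\emph{Step 2: the radiation.} For $v\leq0$ set
\[
 N(v)=\int H\bigl(z(x,Y+v)\bigr)\dd x=\widetilde N(v)+N_c(v),
\]
where the two terms come from $H_*$ and $H_c$. They vanish for $v\leq-1-Y$. With $p=p(Y+v)\geq\nu+|v|/3$, inequality \eqref{eq:parab} gives
\[
 0\leq\widetilde N\leq C,\qquad0\leq N_c\leq C\kappa\bigl(1+\log_+(1/p)\bigr).
\]
Hence $N\leq C/\kappa$, $\|N_c\|_{L^1}\leq C\kappa$ and $\|N\|_{L^1}\leq C$. It follows from \eqref{eq:layer} that $|z_y|\leq C$ and $|z-(y-x^2)|\leq C\kappa$ for $y\leq Y$. In particular $Y=O(\kappa)$. Writing $N_*(v)=\int H_*(v-x^2)\,\dd x$, so that $\Phi=\Psi_{N_*}$, we get
\begin{equation}\label{eq:Nest}
 |\widetilde N-N_*|\leq C\kappa,\qquad
 |N_c'(v)|\leq C\kappa\int_\R\frac{\dd x}{(p+x^2)^{3/2}}\leq\frac{C\kappa}{|v|}.
\end{equation}
At $y=Y$, \eqref{eq:zxx} gives $\nu-z=\nu+(1+O(\kappa))(x-\xi)^2$. Therefore
\begin{equation}\label{eq:N0}
 N(0)=\kappa\bigl(1+O(\kappa)\bigr)\log\frac1\nu+O(1)=\kappa^{-1}+O(1).
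\end{equation}
Define the wall $H_\varepsilon=H(\cdot+Y)$. Its layer solution is $z(x,y+Y)-Y$, so $\Phi_\varepsilon=\Psi_N$.

\emph{Step 3: the peak.} For $\sigma\leq v\leq0$ we have $k((v-\sigma)/r)\leq2|\sigma|/r$. So \eqref{eq:poisson} and \eqref{eq:Nest} give
\[
 |\Psi_{N_c}|\leq\int_u^v\frac{C\kappa}{|\sigma|}\,\frac{|\sigma|}r\,\dd\sigma\leq C\kappa.
\]
Applying \eqref{eq:three} to $\widetilde N-N_*$, we conclude that $|\Phi_\varepsilon-\Phi|\leq C\kappa$ on $\{v\leq0\}$. Every maximum point of $|\Phi_\varepsilon|$ is thus close to the peak of $\Phi$, and $\Phi_\varepsilon>0$ there.

We have $N\geq N_*-C\kappa$ and $\|N-N_*\|_{L^1}\leq C\kappa$. By \eqref{eq:three}, $r\partial_v\Phi_\varepsilon\geq r\partial_v\Phi-C\kappa>0$ in a fixed neighborhood of that peak. So the maximum points lie on $v=0$. For $r$ near $r_0(\Phi)>1/2$, the interval $[-2r,0]$ contains the support of $N$, and
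\[
 \Phi_\varepsilon(-r,r)=\frac1r\int_{-\infty}^0N(\sigma)\,\dd\sigma+\frac1{r^2}\int_{-\infty}^0\sigma N(\sigma)\,\dd\sigma.
\]
This is $O(\kappa)$-close in $C^2$ to $\Phi(-r,r)$. Hence $\Phi_\varepsilon$ is peaked. Finally \eqref{eq:three} and \eqref{eq:N0} give $r_0\alpha=\kappa^{-1}+O(1)$. So $1/(r_0\alpha)=\kappa+O(\kappa^2)$ is interior to $\I$ once $\kappa$ is fixed small enough.
\end{proof}

\section{Completion of the target and construction of blowup}\label{sec:completion}

\subsection{From a fixed point to a smooth solution}

\begin{lemma}\label{lem:close}
Fix $g$. Let $f\in X^s_T$, $0<\lambda<1$ and $\tau\leq0$, with $\tau-\lambda T>-T$. Suppose that the solution with $\psi[-T]=f$ exists in $\Co_T\cap\{v\leq\tau,\ t\leq\tau-\lambda T\}$ and that $(\Lambda_\lambda\psi^\tau)[-T]=f$. Then $f\in X^k_T$ for all $k$. With $t_*=\tau/(1-\lambda)$, the solution is smooth on $\Co_T\cap\{v\leq t_*,\ t<t_*\}$ and satisfies $\psi(\tau+\lambda t,\lambda r)=-\psi(t,r)$ there.
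\end{lemma}
\begin{proof}
The similarity $S(t,r)=(\tau+\lambda t,\lambda r)$ maps $\Co_T$ into itself and fixes $(t_*,0)$. Let $L$ send the data of a free wave $b$ to $(-b\circ S)[-T]$. By \eqref{eq:shrink} and the energy estimate, $\|L^n\|\leq C_k\lambda^n$ on $X^k_T$ for every $k\geq s$. Duhamel's formula gives $f=Lf+\tilde f$. If $f\in X^k_T$, the nonlinearity in \eqref{eq:lift} is bounded in $H^k$, so $\tilde f\in X^{k+1}_T$. Then $f=\sum_{n\geq0}L^n\tilde f\in X^{k+1}_T$, and smoothness follows by induction.

Now extend $\psi$ toward $(t_*,0)$ by the rule $\psi\circ S=-\psi$. Consecutive pieces have the same Cauchy data on their common time slice, so they form a smooth solution.
\end{proof}

We produce such $f$ by Schauder's theorem. Closed bounded convex subsets of $X^s_T$ are compact in $X^{s-1}_T$, and we give them the latter topology. The maps defined below are continuous for it, by the local theory and the continuity of the peak parameters.

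\subsection{Dimension three}

The waves $\Phi_\varepsilon$ of Lemma~\ref{lem:cusp} form a continuous family. Choose $T\geq4$ such that all of them are bounded by $\frac14\min_\I M(\Phi_\varepsilon)$ for $t\leq-T$. Let
\[
 \K=\I\times\{f:\|f\|_{X^s_T}\leq R\},
\]
and associate with $(\varepsilon,f)\in\K$ the data $\Phi_\varepsilon[-T]+f$. Fix $R>0$ so small that the free wave of any such data is peaked, has $M>\frac34\min_\I M(\Phi_\varepsilon)$, and has $1/(r_0\alpha)$ in the interior of $\I$. By compactness the same holds for the background wave $b$ when $\mu$ is small.

Take $\mu=\lambda$ small and put $\varepsilon'=1/(r_0\alpha)(b)$. Let $\psi$ be the solution with the same data for the metric \eqref{eq:g} with
\[
 H=H_{\varepsilon'},\qquad m=M(b),\qquad\delta=\alpha(b)\lambda,\qquad A=A(b,\delta).
\]
Define
\[
 \mathcal R(\varepsilon,f)=\bigl(\varepsilon',\ (\Lambda_\lambda\psi)[-T]-\Phi_{\varepsilon'}[-T]\bigr).
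\]
For small $\lambda$ this map is defined on all of $\K$ and takes values in $\K$. Otherwise there would be counterexamples $(\varepsilon_n,f_n)$ with $\lambda_n\to0$, converging in $\K$. But Proposition~\ref{prop:step} shows that $\mathcal R(\varepsilon_n,f_n)$ is defined for large $n$ and that its second component tends to zero in $X^s_T$.

Fix such a $\lambda$ and a fixed point of $\mathcal R$. The target is the metric associated with this fixed point. Its data satisfy the hypothesis of Lemma~\ref{lem:close} with $\tau=0$, and they are nonzero.

\subsection{Dimensions four and higher}\label{sec:high}

Here the target is fixed in advance, which is what yields stability. For small $\delta$ we use \eqref{eq:g} with
\begin{equation}\label{eq:target}
 H=H_*,\qquad m=M(\Phi),\qquad A=A(\Phi,\delta),\qquad\mu=\delta^{1/4}.
\end{equation}
Choose $T\geq6$ such that $|\Phi^1|\leq m/4$ on $\{v\leq0,\ t\leq2-T\}$, and let
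\[
 \K=\bigl\{B\Phi^1[-T]+f:\ |B-1|\leq\tfrac1{10},\ \|f\|_{X^s_T}\leq R\bigr\}.
\]
By Lemma~\ref{lem:model} we can fix $R>0$ so small that the following holds for the free wave $b$ of any data in $\K$, and for their background wave when $\delta$ is small. The quantity $\max_r|b(-T,r)|$ has a uniform positive lower bound, and $|b|<m/3$ for $t\leq2-T$. For $-3/2\leq\tau\leq-1/2$ the translate $b^\tau$ is peaked on $\Co_{T-2}$, and
\[
 \Bigl|\frac{q(b^\tau)}{q(\Phi)}-1\Bigr|<\frac1{20},\qquad
 \frac m3<M(b^{-3/2})<m,\qquad M(b^{-1/2})>\frac54m.
\]

Let $b$ be the background wave of $f\in\K$. The number $M(b^\tau)$ is the maximum of $|b|$ on $\Co_T\cap\{v\leq\tau\}$, and it is attained only on $v=\tau$. So it increases strictly with $\tau$. Hence there is a unique $\tau\in(-3/2,-1/2)$, continuous in $f$, with $M(b^\tau)=m+\delta$. Let $\psi$ be the solution with data $f$ for the target \eqref{eq:target}, and set
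\[
 \lambda=\delta/\alpha(b^\tau),\qquad\mathcal Rf=(\Lambda_\lambda\psi^\tau)[-T].
\]

We claim that for small $\delta$ the map $\mathcal R$ is defined on $\K$ and takes values in the $X^s_T$-interior of $\K$. Suppose that this fails for $f_n\in\K$ and $\delta_n\to0$. We may assume that $f_n$ and $\tau_n$ converge. Up to time $2-T$ the wall is not reached, so $\psi^\tau$ and $b^\tau$ have the same data on the base of $\Co_{T-2}$. Moreover
\[
 AH_*\Bigl(\frac{|\rho|-m}\delta\Bigr)
 =A(b^\tau,\delta)\,B_nH_*\Bigl(\frac{|\rho|-M(b^\tau)}\delta+1\Bigr),\qquad
 B_n=\frac{q(b^\tau)}{q(\Phi)}\Bigl(1+\frac\delta m\Bigr)^{a-1/2}.
\]
Here $B_n\to B$ with $|B-1|\leq1/20$. Proposition~\ref{prop:step} applies with $T'=T-2$ and $H_n=B_nH_*(\cdot+1)$. With Lemma~\ref{lem:model}(a) it gives $\mathcal Rf_n\to B\Phi^1[-T]$ in $X^s_T$. The limit is an interior point of $\K$, a contradiction.

Fix such a $\delta$. Then $\mathcal R$ has a fixed point $f$, which is interior to $\K$, and Lemma~\ref{lem:close} applies to it. Since $t_*=\tau+O(\delta)$ and $M(b^\tau)>m$, the background wave does not vanish on $\{v\leq t_*\}$. Hence $f$ does not vanish on the base of that cone.

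In fact all data in $\K$ lead to blowup. Iterating $\mathcal R$ produces nested cones in $\Co_T$, whose bases have radii $\ell_nT$ with $\ell_n\leq(C\delta)^n\to0$. On each base the rescaled data of $\pm\psi$ belong to $\K$, so $\max|\psi|$ is bounded below there. Thus $w=\psi/r$ is unbounded, and no smooth solution with data in $\K$ exists up to $t=0$.

\subsection{Localized data and the singularity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In every dimension $d\geq3$ we have found a metric of the form \eqref{eq:g}, and smooth data $f$ on the ball of radius $T$, to which Lemma~\ref{lem:close} applies with a nonzero solution. The curvature bounds follow from \eqref{eq:curv}. Extend $f/r$ to a smooth compactly supported radial pair on $\R^{d+2}$. Translate and dilate so that the initial time is $0$ and $t_*=1$. During its lifespan, the resulting solution agrees on $\{r\leq1-t\}$ with the one from Lemma~\ref{lem:close}.

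To exclude an earlier singularity outside the cone we follow \cite{Wei}. The conserved energy controls $\int\psi_r^2r^{d-1}\dd r$, so the Cauchy--Schwarz inequality gives $|\psi(t,r)|\leq Cr^{1-d/2}$. Let $t\leq t_1<1$. Then $w$ is bounded for $r\geq1-t_1$ by this estimate, and for $r\leq1-t_1$ by smoothness inside the cone. So the solution exists on $[0,1)$, and \eqref{eq:dss} holds.

By \eqref{eq:dss}, the maximum in \eqref{eq:rate} multiplied by $1-t$ is a continuous periodic function of $\log(1-t)$. If it vanished at some time, the data on that section of the cone would be zero. The solution would then vanish in the cone at all later times, and by \eqref{eq:dss} in the whole cone, which is false. This proves \eqref{eq:rate}.

Assertion (i) holds because $f$ is interior to the set $\K$ of Section~\ref{sec:high}. For (ii), the parameters \eqref{eq:target} satisfy
\[
 A=O\bigl(\delta^{(d-4)/2}\bigr),\qquad\frac A{\delta\mu}=O\bigl(\delta^{(2d-13)/4}\bigr),
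\]
while $m$ and $H_*$ do not depend on $\delta$. By \eqref{eq:curv}, as $\delta\to0$ we have $g/g_\mu\to1$ uniformly if $d\geq5$, and $g''/(\mu g)\to1$ uniformly if $d\geq7$. Multiplying the metric by $\mu$ does not change the wave maps equation, and gives (ii) for small $\delta$.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} and \cite{STZ} show that, among the dimensions $d\geq2$, pinched negative curvature guarantees global regularity of corotational wave maps exactly when $d=2$. Proposition~\ref{prop:noss} and \cite{Wei} show that six is the first supercritical dimension in which the singularity can be self-similar.

Some questions are not answered here. For $d=3$ the wall is adjusted to the solution, and we prove no stability. For $d\geq4$ we obtain an open set of corotational blowup data, but we do not prove convergence to the discretely self-similar solution, and we do not treat perturbations without symmetry. The argument also needs the wall, so it does not decide whether corotational maps into hyperbolic space itself can blow up.

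\end{document}
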